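\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ntr}{ntr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\br}{\mathbf{r}}
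\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\sH}{\mathsf{H}}

\title{Extended $\beta$-extensions and the explicit Jacquet--Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every endo-class and every inner form of~$\GL(n)$ over a non-archimedean local field, we normalize the reduction to level zero so that it commutes exactly with parabolic induction, the local Langlands correspondence and the Jacquet--Langlands correspondence. The resulting extended $\beta$-extensions on inner forms are computed by a trace identity. This describes the Jacquet--Langlands correspondence in terms of types for all discrete series, in every residue characteristic.
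\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

Let~$F$ be a non-archimedean local field of residue characteristic~$p$, and let $G=\GL_m(D)$ be an inner form of~$\GL_n(F)$.
Type theory describes the irreducible complex representations of~$G$ by wild data, called endo-classes, together with level zero data on smaller groups.
The level zero data depend on the choice of a $\beta$-extension, and Dotto~\cite{Dot18} made a canonical such choice.
He proved that the level zero part of a simple representation of~$\GL_n(F)$ can then be read off from the restriction to inertia of its Langlands parameter, that the chosen $\beta$-extensions for~$\GL_n(F)$ are compatible with parabolic induction, and that the Jacquet--Langlands correspondence preserves level zero parts.
Since a $\beta$-extension is a representation of a compact group, these results concern inertial classes, and they leave an unramified twist undetermined.
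In this paper we prove exact versions of them, valid for all irreducible representations of all inner forms.

To state our results, fix an endo-class~$\Theta$ with a parameter field $P=F[\beta]$ whose degree~$\delta$ divides~$n$.
Let~$B^\times$ be the centralizer of~$P$ in~$G$.
A maximal simple character~$\theta$ of endo-class~$\Theta$ determines a maximal order $\fB\subset B$, groups $H^1\subset J^1\subset J\subset\bJ$, and a Heisenberg representation~$\eta$ of~$J^1$.
Here~$\bJ$ is the normalizer of~$\theta$, and $\bJ/J^1=\fK(\fB)/U^1(\fB)$.
By a \emph{marking} of~$G$ we mean a support-preserving isomorphism $\cH(B^\times,U^1(\fB))\to\cH(G,\eta)$ of Hecke algebras.
Markings exist by a theorem of Chinello~\cite{Chi19}, and they form a torsor under the tame characters of~$P^\times$.
Each of them defines an equivalence
\[
\cF:\Rep_\Theta(G)\to\Rep_0(B^\times)
\]
from representations of endo-class~$\Theta$ to level zero representations.
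It also defines an \emph{extended $\beta$-extension}~$\bk$, that is, a representation of~$\bJ$ whose restriction to~$J$ is a $\beta$-extension.

On the Galois side, $\Theta$ corresponds to an irreducible representation~$\alpha$ of wild inertia, with stabilizer~$W_T$ for a tame extension~$T/F$.
The tame quotients of~$W_T$ and~$W_P$ are naturally identified.
We fix an extension~$\rho$ of~$\alpha$ to~$W_T$.

\begin{thm}\label{introLLC}
(Theorem~\ref{canonical}.)
The group~$G$ has a unique marking such that
\[
\rec(\pi)\cong\Ind_T^F\bigl(\rho\otimes\rec(\cF\pi)\bigr)
\]
for every irreducible~$\pi$ in~$\Rep_\Theta(G)$.
As~$G$ varies, the resulting equivalences commute with parabolic induction and with the Jacquet--Langlands correspondence.
The resulting extended $\beta$-extension satisfies
\[
\Hom_{J^1}(\bk,\pi)\cong(\cF\pi)^{U^1(\fB)}
\]
as representations of~$\bJ/J^1$, for every~$\pi$ in~$\Rep_\Theta(G)$.
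\end{thm}

If $\det\rho$ has $p$-power order on inertia, then restricting to~$J$, to inertia and to simple representations gives back the main theorem of~\cite{Dot18}.
Every irreducible representation of~$G$ is induced from representations with pairwise distinct endo-classes, and~$\rec$ is additive on such products, so Theorem~\ref{introLLC} applies to the whole dual of~$G$.
It also sharpens the Comparison Theorem of Bushnell and Henniart~\cite{BH14}, which involves one incompletely known character for each multiple~$n$ of~$\delta$: all of them are now determined by the case $n=\delta$.

Theorem~\ref{introLLC} alone does not say how to find the marking of an inner form from that of the split group, and our second result answers this question.
For fixed~$D$, call a family of markings of the groups~$\GL_m(D)$ \emph{coherent} if the equivalences commute with parabolic induction.
We will see that such a family is determined by any one of its members.
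Let $G'=\GL_m(D)$ be the smallest group in the family, so that the centralizer of~$P$ is a division algebra, say of reduced degree~$d'$.
A marking of~$G'$ is the same as an extension~$\bk'$ of~$\eta'$ to~$\bJ'$.
The split form of~$G'$ is $\GL_n(F)$ with $n=d'\delta$.
A marking of this group gives an extension~$\bk^\flat$ of the Heisenberg representation attached to an Iwahori order of~$M_{d'}(P)$.

In Section~\ref{matchingsection} we define when two elements $x$ and~$x'$ of valuation one in the domains of~$\bk^\flat$ and~$\bk'$ \emph{match}.
This is a stable conjugacy condition which does not involve any representation.
Writing~$\be$ for the residue field of~$P$ and~$q$ for its order, we put
\[
\ntr\bk(x)=(-\sqrt q\,)^{-\dim_{\be}(J^1/H^1)^x}\,\tr\bk(x).
\]

\begin{thm}\label{introJL}
(Theorems~\ref{JLcommutes} and~\ref{explicit}.)
Given a coherent family of markings of the split groups, there is a unique coherent family for~$D$ such that $\cF\circ\JL=\JL\circ\,\cF'$ on all discrete series of endo-class~$\Theta$.
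It is characterized by the identity
\[
\ntr\bk'(x')=(-1)^{n-m+d'-1}\,\ntr\bk^\flat(x)
\]
for all matching~$x$ and~$x'$.
\end{thm}

The level zero Jacquet--Langlands correspondence is known explicitly~\cite{SZ05,BH11b}.
Hence Theorem~\ref{introJL} describes the correspondence in terms of types for every discrete series representation, with no condition on~$p$, on~$\Theta$, on~$D$ or on the parametric degree.
Exact descriptions in positive level were available for essentially tame cuspidal representations~\cite{BH11}, for simple supercuspidals~\cite{IT}, and for totally wild representations of maximal parametric degree when $p\ne2$~\cite{BH17}.
The dyadic case and the case of smaller parametric degree are left open in~\cite{BH17}.
In general the correspondence was known up to an unramified twist~\cite{SS19,Dot22}.

There is one thing that we do not do.
The markings of Theorem~\ref{introLLC} are all computed from the type of a single cuspidal representation of~$\GL_\delta(F)$, namely $\rec^{-1}(\Ind_T^F\rho)$, and we give no formula for this type in terms of~$\rho$.
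That problem contains the explicit Langlands correspondence for totally wild representations.
Theorem~\ref{introJL} does not depend on it.

Let us place the remaining results and the methods in context.
Equivalences compatible with Langlands parameters can be constructed one Bernstein block at a time, see~\cite{Dat17}.
The point of Theorem~\ref{introLLC} is that a single support-preserving isomorphism works for all blocks of endo-class~$\Theta$, coherently in~$G$.
For tame groups and under hypotheses on~$p$, reductions to depth zero are constructed in~\cite{AFMO,DF26}, and their relation with Langlands parameters is studied in~\cite{DF26,Mis26}.
They do not apply to endo-classes with wildly ramified parameter field.
Compatible families of $\beta$-extensions inside a fixed group are studied in~\cite{HKSS,SY26}.

The idea of passing to a larger group and reducing modulo a primitive prime divisor comes from~\cite{SS19} and~\cite{Dot18}.
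Bushnell and Henniart~\cite{BH17} compare inner forms by a conjugation over the completed maximal unramified extension, and our descent to the centralizer of an unramified field is in the spirit of~\cite{BH11}.
The main new ingredient is Proposition~\ref{traceidentity}, which matches the traces of a single element on the $\theta$-isotypic subspaces of corresponding representations.
Its proof adapts the twisting argument of Shintani descent~\cite{Shi76}, in a form close to Kottwitz's treatment of unit elements~\cite{Kot86}.
It needs neither a Lagrangian subgroup nor cuspidality.

\subsection{Notation and conventions.}
Representations are smooth and complex unless we say otherwise, and $\pi^\theta$ is the $\theta$-isotypic subspace of~$\pi$.
For a local field~$L$ we write $\cO_L$, $\varpi_L$, $\mu_L$ and~$L_b$ for its integers, a uniformizer, its roots of unity of order prime to~$p$ and its unramified extension of degree~$b$.
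For a hereditary order~$\fA$ we write $U(\fA)$, $U^i(\fA)$ and~$\fK(\fA)$ for its unit group, its congruence subgroups and its normalizer.
Normalized parabolic induction is denoted~$\times$, and $\nu=|\Nrd|$.
Discrete series means essentially square-integrable.

We use the following facts from~\cite{DKV,Tad90,Bad02,Bad07}.
If~$\pi$ is a cuspidal representation of~$\GL_m(D)$, there is a unique $s=s(\pi)>0$ such that $\pi\times\pi\nu^s$ is reducible, and~$s$ is an integer dividing the reduced degree of~$D$.
The representation $\pi\nu^{s(1-a)/2}\times\dots\times\pi\nu^{s(a-1)/2}$ has a unique irreducible quotient~$\St_a(\pi)$, and these are all the discrete series.
The correspondence~$\JL$ from discrete series of~$\GL_m(D)$ to those of~$\GL_n(F)$ is characterized by the relation $\chi_{\JL(\pi)}=(-1)^{n-m}\chi_\pi$ on regular elliptic elements with the same characteristic polynomial.
For cuspidal~$\pi$ there is a cuspidal~$\pi_0$ such that
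\begin{equation}\label{JLsegments}
\JL(\St_a(\pi))=\St_{as(\pi)}(\pi_0)\quad\text{for all }a\geq1.
\end{equation}
By~\cite{Dot22}, $\JL$ preserves endo-classes.
The parameter of the Langlands quotient of a product of discrete series $\pi_1\times\dots\times\pi_k$ is by definition $\bigoplus_i\rec(\JL\pi_i)$.
Characters are locally integrable in every characteristic~\cite{Lem96,Lem04}.

Throughout the paper we fix~$\Theta$ and $P=F[\beta]$.
We write $\delta=[P:F]$ and $e=e(P/F)$, and we let $E\subset T\subset P$ be the maximal unramified and maximal tame subextensions of~$P/F$.
The residue field of~$P$ is~$\be$, of order~$q$, and its extension of degree~$b$ is~$\be_b$.
The group of tame characters of~$P^\times$ is~$X(P)$.
We allow the trivial endo-class, for which $P=F$, $H^1=J^1=U^1(\fA)$ and $\theta=1$.

For $b>6$, Zsigmondy's theorem gives a prime~$\ell_b$ modulo which~$p$ has order $[\be_b:\mathbb F_p]$.
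Then $\ell_b>b$, and~$\ell_b$ divides the order of~$\be_b^\times$ but not that of the multiplicative group of any proper subfield.

\section{Reduction to level zero.}

\subsection{Markings.}
Fix a central division algebra~$D$ of reduced degree~$d$, and put $d'=d/(d,\delta)$.
The smallest matrix algebra~$A_1$ over~$D$ containing~$P$ has reduced degree~$d'\delta$.
The centralizer of~$P$ in~$A_1$ is a division algebra~$D'$ of reduced degree~$d'$, and~$P^\times$ normalizes a unique hereditary order~$\fA_1$.
For $b\geq1$, which we call the \emph{rank}, put
\[
G_{b}=G_{b,D}=\GL_b(A_1),\qquad \fA=M_b(\fA_1),\qquad B=M_b(D'),\qquad\fB=M_b(\cO_{D'}).
\]
Thus $G_{r,F}=\GL_{r\delta}(F)$, and $G_{b,D}$ is an inner form of~$G_{bd',F}$.

All the simple characters below are transfers of one fixed simple character of endo-class~$\Theta$ attached to~$\beta$; see~\cite{BK93,Sec04,Sec05}.
In $G=G_b$ we obtain a maximal simple character~$\theta$ of $H^1=1+\fH^1$, its Heisenberg representation~$\eta$ of $J^1=1+\fJ^1$, and the groups $J=U(\fB)J^1$ and $\bJ=\fK(\fB)J^1$.
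The algebra $\cH(G,\eta)$ of compactly supported functions~$\Phi$ satisfying $\Phi(jgj')=\eta(j)\Phi(g)\eta(j')$ is supported on $J^1B^\times J^1$, and each double coset there supports a line.
Let $\Rep_\Theta(G)$ be the product of the Bernstein blocks whose cuspidal support consists of representations of endo-class~$\Theta$.
For $x\in B^\times$, let~$f_x$ be the characteristic function of $U^1(\fB)xU^1(\fB)$.

\begin{defn}
A \emph{marking} of~$G$ is an algebra isomorphism $\Psi:\cH(B^\times,U^1(\fB))\to\cH(G,\eta)$ such that $\Psi(f_x)$ has support $J^1xJ^1$ for every $x\in B^\times$.
\end{defn}

\begin{thm}[See~\cite{Chi17}, \cite{Chi19}, Sections 3 and 5, and~\cite{SS16}]\label{Chinello}
The functors $\tau\mapsto\tau^{U^1(\fB)}$ and $\pi\mapsto\Hom_{J^1}(\eta,\pi)$ are equivalences from $\Rep_0(B^\times)$ and~$\Rep_\Theta(G)$ to the categories of right modules over $\cH(B^\times,U^1(\fB))$ and~$\cH(G,\eta)$.
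For every $\beta$-extension~$\kappa$ there is a marking with $\Psi(f_x)(x)=\kappa(x)$ for all $x\in U(\fB)$.
\end{thm}

\begin{lemma}\label{torsor}
The markings of~$G$ form a torsor under~$X(P)$, where~$\chi$ acts by multiplying $\Psi(f_x)$ by~$\chi(\Nrd x)$.
\end{lemma}
\begin{proof}
Two markings differ by an automorphism $f_x\mapsto c(x)f_x$.
The coefficient of~$f_{xy}$ in $f_x*f_y$ is positive, so $c(xy)=c(x)c(y)$.
Hence~$c$ is a character of~$B^\times$ trivial on~$U^1(\fB)$, and these are exactly the $\chi\circ\Nrd$ with $\chi\in X(P)$.
The converse is clear.
\end{proof}

A marking defines an equivalence $\cF:\Rep_\Theta(G)\to\Rep_0(B^\times)$.
The formula $\bk(x)=\Psi(f_x)(x)$, for $x\in\fK(\fB)$, defines an extension~$\bk$ of~$\eta$ to~$\bJ$.
Since $\Psi(f_x)$ acts on $\Hom_{J^1}(\eta,\pi)$ by $\varphi\mapsto\pi(x)^{-1}\varphi\,\bk(x)$, we have a natural isomorphism of $\bJ$-representations
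\begin{equation}\label{isotypic}
\pi^\theta\cong\bk\otimes(\cF\pi)^{U^1(\fB)}.
\end{equation}
By Frobenius reciprocity it follows that
\begin{equation}\label{compactinduction}
\cF\bigl(\cInd_\bJ^G(\bk\otimes\lambda)\bigr)\cong\cInd_{\fK(\fB)}^{B^\times}\lambda
\end{equation}
for every representation~$\lambda$ of $\bJ/J^1$.

Twisting~$\Psi$ by~$\chi$ twists~$\bk$ by~$\chi$ and~$\cF$ by~$\chi^{-1}$.
Any two $\beta$-extensions differ by a twist through~$\Nrd$, and $\bJ/J$ is cyclic.
So the representations~$\bk$ obtained from markings are exactly the extended $\beta$-extensions.
In rank one we have $B^\times=\fK(\fB)$, and markings correspond bijectively to extensions of~$\eta$ to~$\bJ$.
Finally, $\Psi$ preserves supports and the character~$\nu$ of~$G$ restricts to that of~$B^\times$, so~$\cF$ commutes with twisting by powers of~$\nu$.

In the split case we also need non-maximal orders.
Let $\fB^\flat\subset\fB$ be a principal order, and let $\fA^\flat\subset\fA$ be the order normalized by~$P^\times$ that meets~$B$ in~$\fB^\flat$.
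We mark the objects attached to it with~$\flat$; in particular $\bJ^\flat=\fK(\fB^\flat)J^{1,\flat}$.

\begin{lemma}\label{flat}
Let $D=F$ and fix a marking.
There is a unique extension~$\bk^\flat$ of~$\eta^\flat$ to~$\bJ^\flat$ such that $\pi^{\theta^\flat}\cong\bk^\flat\otimes(\cF\pi)^{U^1(\fB^\flat)}$ for all~$\pi$ in~$\Rep_\Theta(G)$.
\end{lemma}
\begin{proof}
By~\cite[Sections~5.1 and~5.2]{BK93}, the representation~$\eta^\flat$ and the restriction of~$\bk$ to $U^1(\fB^\flat)J^1$ induce the same irreducible representation of~$U^1(\fA^\flat)$.
So $\cInd^G\eta^\flat$ is the summand of $\cInd^G\eta$ cut out by the image under~$\Psi$ of the idempotent attached to~$U^1(\fB^\flat)$.
We obtain an isomorphism $\cH(B^\times,U^1(\fB^\flat))\to\cH(G,\eta^\flat)$, which identifies $(\cF\pi)^{U^1(\fB^\flat)}$ with the multiplicity space of~$\eta^\flat$ in~$\pi$.

For $x\in\fK(\fB^\flat)$, the image of the characteristic function of $xU^1(\fB^\flat)$ is supported in $xU^1(\fA^\flat)$.
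The elements of this coset that intertwine~$\eta^\flat$ are those of~$xJ^{1,\flat}$.
So we can define~$\bk^\flat$ as we defined~$\bk$.
Uniqueness follows by taking $\cF\pi$ to be the trivial representation.
\end{proof}

\subsection{Parabolic induction.}
Let $M=G_{b_1}\times\dots\times G_{b_k}$ be a standard Levi subgroup of $G=G_b$, with upper triangular parabolic $Q=MN$ and opposite unipotent radical~$\overline N$.
We recall three facts from~\cite[Sections~7.1 and~7.2]{BK93}, \cite[Section~5]{SS08} and~\cite[Section~5]{SS16}.
\begin{enumerate}
\item[(a)] The groups $H^1$ and~$J^1$ have Iwahori decompositions with respect to $(\overline N,M,N)$, and~$\theta$ is trivial on $H^1\cap N$ and $H^1\cap\overline N$.
\item[(b)] The group $J^1\cap M$ acts on $\eta^{J^1\cap N}$ by the tensor product~$\eta_M$ of the Heisenberg representations of the factors.
Extend it to a representation~$\eta_Q$ of $J^1_Q=(H^1\cap\overline N)(J^1\cap M)(J^1\cap N)$ trivial on the outer factors.
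Then~$\eta_Q$ induces~$\eta$.
\item[(c)] In any $\beta$-extension, $J\cap N$ acts trivially on~$\eta^{J^1\cap N}$.
\end{enumerate}
Facts (a) and~(b) also hold when $D=F$, $\fB^\flat=M_a(\fI)$ for an Iwahori order $\fI\subset M_h(\cO_P)$, and $M=G_h^{\times a}$.

\begin{pp}\label{coherent}
Every marking of one of the groups~$G_b$ belongs to a unique family of markings of all the~$G_b$ such that
\[
\cF(\pi_1\times\dots\times\pi_k)\cong\cF\pi_1\times\dots\times\cF\pi_k
\]
for all~$\pi_i$ in~$\Rep_\Theta(G_{b_i})$.
We call these families \emph{coherent}.
\end{pp}
\begin{proof}
Fix a marking~$\Psi$ of~$G_b$.
We first construct compatible markings of the factors of~$M$.

Let $U=U^1(\fB)(U(\fB)\cap N)$, which is the pro-$p$ radical of a parahoric subgroup of~$B^\times$.
Let~$\tilde\eta$ be the extension of~$\eta_Q$ to $\tilde J=J_Q^1(J\cap N)$ that is trivial on~$J\cap N$.
By (b) and~(c), it induces the restriction of~$\bk$ to~$UJ^1$.
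As in Lemma~\ref{flat}, $\Psi$ therefore restricts to an isomorphism $\cH(B^\times,U)\to\cH(G,\tilde\eta)$, which identifies $(\cF\pi)^U$ with $\Hom_{\tilde J}(\tilde\eta,\pi)$.

Let $x\in M\cap B^\times$.
The elements of $\cH(G,\tilde\eta)$ supported in $UJ^1xJ^1U$ correspond to the functions supported on~$UxU$, so they form a line.
Since~$x$ intertwines~$\eta_M$, it intertwines~$\tilde\eta$.
Hence this line consists of the functions supported on~$\tilde Jx\tilde J$.

If~$z$ is a strongly positive element of the centre of~$M$, the characteristic function of~$UzU$ is invertible (\cite[Proposition~6.7]{MP96}, \cite[II.10]{Vig98}), and so is its image.
Now \cite[Theorems~7.2 and~7.9]{BK98} apply on both sides and give injective homomorphisms
\[
j_B:\cH(M\cap B^\times,U\cap M)\to\cH(B^\times,U),\qquad j_G:\cH(M,\eta_M)\to\cH(G,\tilde\eta).
\]
They preserve the supports of positive elements.
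After rescaling by modulus characters, restriction along them computes the normalized Jacquet functors.
Every double coset of the Levi subgroup becomes positive after multiplication by a power of~$z$.
So $j_G^{-1}\Psi j_B$ is defined, and it is a support-preserving isomorphism.
By the proof of Lemma~\ref{torsor}, it is a tensor product of markings of the~$G_{b_i}$.
The corresponding equivalences commute with the Jacquet functor, hence by adjunction with parabolic induction.

Apply this to $M=G_1^{\times b}$.
We get equivalences $\chi_1\cF_1,\dots,\chi_b\cF_1$ for~$G_1$, where~$\cF_1$ comes from a marking and $\chi_i\in X(P)$.
For $\psi\in X(P)$, let $\pi_\psi=\cF_1^{-1}(\psi\circ\Nrd)$.
The cuspidal support of $\cF(\pi_{\psi_1}\times\dots\times\pi_{\psi_b})$ is the multiset of the $\chi_i\psi_i\circ\Nrd$, and it does not change when the~$\psi_i$ are permuted.
Taking one of the~$\psi_i$ generic and the others trivial, we find that all the~$\chi_i$ are equal.
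The same test shows that~$\Psi$ is compatible with only one marking of~$G_1$.

We have defined an $X(P)$-equivariant map from markings of~$G_b$ to markings of~$G_1$, and it is bijective by Lemma~\ref{torsor}.
By transitivity of induction and the same test, the markings constructed above on the factors of a general~$M$ have the same image as~$\Psi$.
This proves the proposition.
\end{proof}

The next lemma computes the extended $\beta$-extensions of a coherent family from the one in rank one.
Indeed, a character $\chi\circ\Nrd$ of~$\bJ$ is determined by its restriction to~$\bJ\cap M$.

\begin{lemma}\label{kappacompatible}
In a coherent family, $\bk_b^{J^1\cap N}\cong\bk_{b_1}\otimes\dots\otimes\bk_{b_k}$ as representations of~$\bJ\cap M$.
The same holds for the representations~$\bk^\flat$ attached to $M_a(\fI)$ and~$\fI$, with $M=G_h^{\times a}$.
\end{lemma}
\begin{proof}
Let $\pi=\cF^{-1}(1)$.
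By~(\ref{isotypic}), the $\eta_Q$-isotypic subspace of~$\pi$ is $\bk_b^{J^1\cap N}$.
The unnormalized Jacquet module~$\pi_N$ is the tensor product of the representations $\cF^{-1}(1)$ of the factors, twisted by a positive character of~$M$ that is trivial on~$F^\times$.
This character is trivial on~$\bJ\cap M$, which is compact modulo~$F^\times$.
So the $\eta_M$-isotypic subspace of~$\pi_N$ is $\bigotimes_i\bk_{b_i}$.

By Jacquet's lemma for admissible representations, the projection $\pi\to\pi_N$ maps the first subspace onto the second.
It is $\bJ\cap M$-equivariant, and the dimensions agree.
For~$\bk^\flat$ the proof is the same, using Lemma~\ref{flat}.
\end{proof}

\begin{rk}\label{classification}
The equivalences of a coherent family commute with induction and with twisting by powers of~$\nu$.
Hence they preserve cuspidality, the invariant~$s(\pi)$ and the operations~$\St_a$.
By Lemma~\ref{kappacompatible} the central character of~$\bk_b$ is the $b$-th power of that of~$\bk_1$.
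So~$\cF$ shifts the exponents of all discrete series by the same constant, and it preserves Langlands quotients.
\end{rk}

\section{Comparison with Langlands parameters.}

In this section $D=F$.

\subsection{Cuspidal representations.}
Let~$\alpha$ be an irreducible representation of wild inertia whose $W_F$-orbit corresponds to~$\Theta$ under the Ramification Theorem of~\cite{BH14}.
The field fixed by its stabilizer is identified with~$T$ by requiring that the endo-class over~$T$ attached to~$\alpha$ be that of the interior lift of~$\theta$.
This identification does not depend on the rank, because interior lifting commutes with transfer~\cite[Section~7]{BH96}.
Fix an extension~$\rho$ of~$\alpha$ to~$W_T$.

Since $P/T$ is totally wildly ramified, we can identify tame representations of~$W_T$ and~$W_P$.
On characters, this identification is composition with~$\Nm_{P/T}$.
A tame~$\sigma$ is determined by $\Ind_T^F(\rho\otimes\sigma)$, and it is irreducible if and only if the induction is.
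For~$\sigma$ tame and irreducible of dimension~$r$, put
\[
\pi(\sigma)=\rec^{-1}\bigl(\Ind_T^F(\rho\otimes\sigma)\bigr),\qquad\tau(\sigma)=\rec^{-1}(\sigma)=\cInd_{\fK(\fB)}^{\GL_r(P)}\lambda(\sigma).
\]
If $\sigma=\Ind_{P_r}^P\xi$, then~$\lambda(\sigma)$ has central character~$\det\sigma$, and it restricts to the cuspidal representation of~$\GL_r(\be)$ with Green parameter~$\xi|_{\be_r^\times}$.
We need two results from the literature.

\begin{thm}[See~\cite{BH14}, Comparison Theorem, and~\cite{BHcong}, Section 4.5]\label{BHcomparison}
For each~$r$ there is an extended $\beta$-extension~$\bk$ in~$G_r$ such that $\pi(\sigma)\cong\cInd_\bJ^{G_r}(\bk\otimes\lambda(\sigma))$ for all irreducible tame~$\sigma$ of dimension~$r$.
\end{thm}

The na\"ive correspondence of~\cite{BH14} has this form by construction, and it differs from the Langlands correspondence by a tame twist independent of~$\sigma$.
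We have absorbed this twist into~$\bk$.

For $\ell\neq p$, fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$ and write~$\br_\ell$ for semisimplified reduction.

\begin{thm}[See~\cite{Vig01}, Th\'eor\`eme principal]\label{Vigneras}
Let $\pi,\pi_1,\dots,\pi_k$ be integral cuspidal representations of general linear groups over~$F$.
If each $\br_\ell(\rec\pi_i)$ is irreducible and their sum is $\br_\ell(\rec\pi)$, then the irreducible representation~$\br_\ell(\pi)$ has supercuspidal support $\br_\ell(\pi_1),\dots,\br_\ell(\pi_k)$.
In particular, it occurs in $\br_\ell(\pi_1\times\dots\times\pi_k)$.
\end{thm}

\subsection{The case of~$\GL_n(F)$.}
By Theorem~\ref{BHcomparison} and~(\ref{compactinduction}), the group~$G_1$ has a unique marking such that $\cF\pi(\chi)=\chi$ for all $\chi\in X(P)$.

\begin{thm}\label{splitLLC}
For the coherent family containing this marking, $\rec(\pi)\cong\Ind_T^F(\rho\otimes\rec(\cF\pi))$ for every~$r$ and every irreducible~$\pi$ in~$\Rep_\Theta(G_r)$.
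\end{thm}
\begin{proof}
By Remark~\ref{classification} it suffices to treat cuspidal~$\pi$.
Theorem~\ref{BHcomparison} gives characters $\mu_r\in X(P)$, with $\mu_1=1$, such that $\cF\pi(\sigma)=\mu_r\tau(\sigma)$ whenever $\dim\sigma=r$.
It is enough to prove that~$\mu_r$ is unramified and $\mu_r^r=1$, since such a twist fixes every~$\tau(\sigma)$.

Twisting~$\rho$ and the markings by the same unramified character, we may assume that~$\rho$ has finite image.
Then so does~$\bk_1$, and hence every~$\bk_r$.
Comparing central characters, we see that every~$\mu_r$ has finite order.

Fix~$r$.
Take $b=ar$ with~$a$ so large that $\ell=\ell_b$ does not divide the order of~$\mu_r$.
Let $t\in\{1,r\}$, and let~$\xi$ be a $P$-regular tame character of~$P_t^\times$ of finite order.
Let~$\omega$ be a character of~$P_b^\times$ of order~$\ell$ that is trivial on~$\varpi_P$.
Then $\sigma=\Ind_{P_b}^P(\omega\cdot\xi\circ\Nm)$ is irreducible, and it is congruent modulo~$\ell$ to
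\[
\Ind_{P_b}^P(\xi\circ\Nm)=\sigma_1\oplus\dots\oplus\sigma_{b/t},
\]
where the~$\sigma_i$ are unramified twists of~$\Ind_{P_t}^P\xi$.
Since $\ell\nmid q^t-1$, each~$\br_\ell(\sigma_i)$ is irreducible.
By Clifford theory, so is the reduction of $\Ind_T^F(\rho\otimes\sigma_i)$.
Hence Theorem~\ref{Vigneras} shows that $\br_\ell\pi(\sigma)$ occurs in $\br_\ell(\pi(\sigma_1)\times\dots\times\pi(\sigma_{b/t}))$.

Taking $\theta$-isotypic subspaces is exact and commutes with reduction, because~$H^1$ is a pro-$p$ group.
Moreover $\br_\ell(\bk_b)$ is irreducible on~$J^1$, so it can be cancelled from~(\ref{isotypic}).
By coherence we obtain an inequality
\[
\br_\ell\bigl(\mu_b\lambda(\sigma)\bigr)\leq\br_\ell\Bigl(\bigl(\mu_t\tau(\sigma_1)\times\dots\times\mu_t\tau(\sigma_{b/t})\bigr)^{U^1(\fB)}\Bigr)
\]
of representations of~$\bJ/J^1$.
It has two consequences.
\begin{enumerate}
\item The element~$\varpi_P$ acts by a scalar on each side, and $\det\sigma\equiv\prod_i\det\sigma_i$.
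So $\mu_b(\varpi_P)^b\equiv\mu_t(\varpi_P)^b$ modulo~$\ell$.
\item On~$\GL_b(\be)$, the right side is the reduction of a Harish-Chandra induction of cuspidal representations with parameter~$\mu_t\xi$.
Characters in the same $\ell$-block have semisimple labels with conjugate $\ell$-regular parts~\cite{BM89}.
So $\mu_b\xi$ and~$\mu_t\xi$ are $\Gal(\be_t/\be)$-conjugate as characters of~$\be_t^\times$, where~$\mu_b$ and~$\mu_t$ are inflated through the norm.
\end{enumerate}

For $t=1$ we find that~$\mu_b$ is unramified and $\mu_b(\varpi_P)^b\equiv1$.
Now take $t=r$ and, as in~\cite{Dot18}, let~$\xi$ restrict to a generator of the character group of~$\be_r^\times$.
By~(2) we have $\mu_r=\xi^{q^i-1}$ on~$\be_r^\times$ for some $0\leq i<r$.
Then $q^r-1$ divides $(q^i-1)(q-1)$, which forces $i=0$.
So~$\mu_r$ is unramified.
By~(1) and the choice of~$\ell$ we have $\mu_r(\varpi_P)^{ar}=1$.
This holds for all large~$a$, hence $\mu_r^r=1$.
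\end{proof}

\section{Matching of traces.}\label{matchingsection}

Fix~$D$ and a rank~$b$.
From now on primed symbols refer to $G'=G_{b,D}=\GL_m(D)$ and its maximal simple character.
Unprimed symbols refer to the split form $G=G_{bd',F}=\GL_n(F)$ and to the order $\fB=M_b(\fI)$, where $\fI\subset M_{d'}(\cO_P)$ is the standard Iwahori order.
So we drop the symbol~$\flat$.
Let~$\varpi$ be the standard generator of the radical of~$\fI$, with $\varpi^{d'}=\varpi_P$.
We embed objects of rank one diagonally in rank~$b$.

\subsection{Matching elements.}
A subscript~$E$ denotes intersection with the centralizer of~$E$.
Thus~$A_E$ and~$A'_E$ are central simple $E$-algebras of reduced degree~$bed'$.
Let~$\breve E$ be the completion of the maximal unramified extension of~$E$.
Put $\breve A=A_E\otimes_E\breve E$, with Frobenius automorphism~$\Fr$.
We write $\breve\fA,\breve\fB,\breve H^1,\breve J^1,\breve J$ for the orders and groups obtained from $\fA_E,\fB,H^1_E,J^1_E,J_E$ by extending the underlying lattices to~$\cO_{\breve E}$.

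We will use Lang's theorem for these groups and for unit groups of other orders.
All of them are inverse limits of connected algebraic groups over~$\overline{\be}$.

\begin{lemma}\label{identification}
There is an isomorphism $A'_E\otimes_E\breve E\cong\breve A$, which is the identity on~$P$ and is obtained in rank~$b$ from rank one by taking matrices, with the following properties.
\begin{enumerate}
\item The Frobenius of~$A'_E$ becomes $\Fr'=\ad(\varpi^k)\circ\Fr$ for an integer~$k$.
\item The orders and groups above are also the extensions of their primed analogues.
\item There is a character~$\breve\theta$ of~$\breve H^1$, trivial on a congruence subgroup and normalized by~$\varpi$ and~$\breve J$, which restricts to~$\theta$ on~$H^1_E$ and to~$\theta'$ on~$H'^1_E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start in rank one, and let $L/E$ be a finite unramified extension splitting~$A'_E$.
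Then $P\otimes_EL$ is a field, and both~$\fB$ and~$\fB'$ extend to Iwahori orders of its centralizer.
By the Skolem--Noether theorem there is an isomorphism $A'_E\otimes L\cong A_E\otimes L$ that is the identity on~$P$ and identifies these two orders.
It then identifies $\fA'_E\otimes\cO_L$ with $\fA_E\otimes\cO_L$, by~\cite[1.2.1]{BK93}.
Take matrices to pass to rank~$b$.

By~\cite[Sections~5 and~6]{BSS}, the groups with subscript~$E$ are those attached to~$\beta$ over the base field~$E$, and the restrictions of~$\theta$ and~$\theta'$ to them are simple characters that are transfers of each other.
The lattices defining these groups commute with unramified base change~\cite{Sec04}, which gives~(2).
Extend the additive character of~$E$ to one of~$\breve E$ that is trivial on the maximal ideal.
By the definition of simple characters and of transfer in~\cite[Section~3.3]{Sec04}, over every finite unramified extension of~$L$ there is a simple character attached to~$\beta$ that restricts to both~$\theta$ and~$\theta'$.
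All of these are trivial on a congruence subgroup of fixed level, and a limit point of them gives~(3).

Finally, in rank one the two Frobenius automorphisms differ by conjugation by an element that commutes with~$P$ and normalizes~$\breve\fB$.
This element lies in $\varpi^kU(\breve\fB)$ for some~$k$.
By Lang's theorem we can make it equal to~$\varpi^k$ by composing our isomorphism with conjugation by an element of~$U(\breve\fB)$.
This does not affect (2) and~(3).
\end{proof}

We fix such an isomorphism.
The element~$\varpi$ is fixed by~$\Fr'$, so it is also a uniformizer of~$D'$.

\begin{defn}
Two elements $x\in\varpi J_E$ and $x'\in\varpi J'_E$ \emph{match} if they are conjugate under~$\breve J$.
\end{defn}

\begin{lemma}\label{Langequation}
Every element of either coset matches an element of the other.
If~$x$ and~$x'$ match, there is $j\in\breve J$ such that
\begin{equation}\label{Lang}
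x'=jxj^{-1}\qquad\text{and}\qquad\varpi^k\,\Fr(j)=jx^k.
\end{equation}
\end{lemma}
\begin{proof}
Given~$x$, Lang's theorem solves the second equation, and then $jxj^{-1}$ is fixed by~$\Fr'$.
The other direction is symmetric.

Now assume that $x'=jxj^{-1}$ is fixed by~$\Fr'$.
Then $c=x^{-k}j^{-1}\varpi^k\Fr(j)$ lies in the centralizer of~$x$ in~$\breve J$.
This centralizer is the unit group of a $\Fr$-stable order, so $c=z\,\Fr(z)^{-1}$ for some~$z$ in it.
Replace~$j$ by~$jz$.
\end{proof}

For $x\in\varpi J_E$, the image of $x^{d'}\varpi_P^{-1}$ in $J/J^1=\GL_b(\be)^{\times d'}$ has pairwise conjugate components.
Let $g(x)\in\GL_b(\be)$ be the first one.
Every element of~$\GL_b(\be)$ arises in this way.
Let $u\in\be^\times$ be the class of~$\varpi_P^e\varpi_F^{-1}$.

\begin{defn}
We call~$x$ \emph{very regular} if $u\,g(x)^e$ generates, over the residue field of~$F$, a subfield of~$M_b(\be)$ isomorphic to~$\be_b$.
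\end{defn}

This condition depends only on~$xJ^1$, and it implies that~$g(x)$ generates a field of degree~$b$ over~$\be$.
Fix an embedding $\be_b\subset M_b(\be)$.
If $b>6$ and $\ell_b\nmid e$, then~$x$ is very regular as soon as $g(x)$ lies in~$\be_b^\times$ and has order divisible by~$\ell_b$.

\subsection{The trace identity.}

\begin{pp}\label{traceidentity}
Let~$x$ be very regular and let~$x'$ match~$x$.
If~$\pi'$ is any discrete series representation of~$G'$ and $\pi=\JL(\pi')$, then
\[
\tr\bigl(x\mid\pi^\theta\bigr)=(-1)^{n-m}\tr\bigl(x'\mid\pi'^{\,\theta'}\bigr).
\]
\end{pp}
\begin{proof}
All Haar measures below have total mass one.
The left side is the integral of $\chi_\pi(y)\theta(x^{-1}y)^{-1}$ over $y\in xH^1$, and the integrand is invariant under conjugation by~$H^1$.

\emph{Step 1: descent to~$E$.}
For $y\in xH^1$, let~$\zeta_y$ be the part of order prime to~$p$ in the topological Jordan decomposition of $y^{ed'}\varpi_F^{-1}\in J$.
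Since~$x$ is very regular, $F[\zeta_x]$ is an unramified field extension of~$E$ of degree~$b$.
In particular the centralizer~$Z$ of~$\zeta_x$ lies in~$A_E^\times$.

Let~$K$ be either~$H^1$ or~$H^1_E$.
For $y\in xK$, the element~$\zeta_y$ lies in~$\zeta_xK$ and has order prime to~$p$, so it is $K$-conjugate to~$\zeta_x$.
It equals~$\zeta_x$ if and only if $y\in x(K\cap Z)$.
The same holds modulo every congruence subgroup, because fixed points of~$\zeta_x$ lift from quotients of a pro-$p$ group.
Therefore the Haar measure on~$xK$ is the average of the $K$-conjugates of the Haar measure on $x(K\cap Z)$.
Since $H^1\cap Z=H^1_E\cap Z$, we obtain
\begin{equation}\label{descent}
\tr\bigl(x\mid\pi^\theta\bigr)=\int_{xH^1_E}\chi_\pi(y)\,\theta(x^{-1}y)^{-1}\,dy.
\end{equation}
The same argument shows that~$\chi_\pi$ is integrable on~$xH^1_E$, and that almost all~$y$ there are regular semisimple.
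These~$y$ are elliptic, since they have an Eisenstein characteristic polynomial over the field~$F[\zeta_y]$.
As~$\zeta_{x'}$ and~$\zeta_x$ have the same minimal polynomial over~$E$, all of this also applies to~$x'$ and~$\pi'$.

\emph{Step 2: twisting.}
Let~$\varphi$ be a function on~$x\breve H^1$ that is invariant under conjugation by~$\breve H^1$ and under translation by some $U^i(\breve\fA)\subset\breve H^1$.
Put $\sH=\breve H^1/U^i(\breve\fA)$ and $\Fr_h=\ad(x^h)\circ\Fr$ for $h\in\mathbb Z$.
We claim that the average of~$\varphi$ over the finite set $x\sH^{\Fr_h}$ does not depend on~$h$.

Inside the group $(\langle x\rangle\breve H^1/U^i(\breve\fA))\rtimes\langle\Fr\rangle$, let~$Y_h$ be the set of commuting pairs $(y,w)$ with $y\in x\sH$ and $w\in\sH x^h\Fr$.
By Lang's theorem, $\sH$ acts transitively on $\sH x^h\Fr$ by conjugation, and the stabilizer of $x^h\Fr$ is~$\sH^{\Fr_h}$.
So the $\sH$-orbits on~$Y_h$ correspond, with the same stabilizers, to the $\sH^{\Fr_h}$-conjugacy classes in~$x\sH^{\Fr_h}$.
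The average in question is therefore
\[
\sum_{(y,w)\in\sH\backslash Y_h}\frac{\varphi(y)}{|\mathrm{Stab}_{\sH}(y,w)|}.
\]
The map $(y,w)\mapsto(y,y^hw)$ is an $\sH$-equivariant bijection $Y_0\to Y_h$, and the claim follows.

\emph{Step 3: comparison.}
Write~$\mathrm{cp}$ for the reduced characteristic polynomial in~$\breve A$.
Let~$\psi$ be a locally constant function of compact support on monic polynomials of degree~$bed'$ over~$E$.
Extend it to polynomials over~$\breve E$ so that it depends only on the coefficients modulo a fixed power of the maximal ideal.
We apply Step~2 to
\[
\varphi(y)=\psi(\mathrm{cp}(y))\,\breve\theta(x^{-1}y)^{-1},
\]
with $h=0$ and~$h=k$.
Conjugation by the element~$j$ of~(\ref{Lang}) takes~$x$ to~$x'$ and the $\Fr_k$-fixed points of~$\breve H^1$ to~$H'^1_E$.
It preserves~$\breve\theta$ and~$\mathrm{cp}$.
It follows that the complex measures
\[
\theta(x^{-1}y)^{-1}dy\ \text{ on }xH^1_E\qquad\text{and}\qquad\theta'(x'^{-1}y')^{-1}dy'\ \text{ on }x'H'^1_E
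\]
have the same image under~$\mathrm{cp}$.
By the character relation, $\chi_\pi$ and $(-1)^{n-m}\chi_{\pi'}$ are given almost everywhere on these sets by the same function of~$\mathrm{cp}$.
The proposition now follows from~(\ref{descent}).
\end{proof}

The proposition applies in particular to the trivial endo-class over~$P$, and we record this case in the form we need.

\begin{lemma}\label{levelzerotrace}
Let $x,x'$ be as in Proposition~\ref{traceidentity}, and let~$\tau'$ be a level zero discrete series representation of $B'^\times=\GL_b(D')$.
Then
\[
\tr\bigl(x\mid\JL(\tau')^{U^1(\fB)}\bigr)=(-1)^{b(d'-1)}\tr\bigl(x'\mid\tau'^{\,U^1(\fB')}\bigr),
\]
where~$x$ and~$x'$ act through $\bJ/J^1$ and~$\bJ'/J'^1$.
\end{lemma}
\begin{proof}
Choose $y\in\varpi U(\fB)\cap xJ^1$, and solve $\varpi^k\Fr(j_B)=j_By^k$ with $j_B\in U(\breve\fB)$.
Then~$y$ is very regular over~$P$ and matches $y'=j_Byj_B^{-1}$, so Proposition~\ref{traceidentity} over~$P$ applies to~$y$ and~$y'$.
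With~$j$ as in~(\ref{Lang}), the class of $jj_B^{-1}$ modulo~$\breve J^1$ is fixed by~$\Fr'$.
Hence~$y'$ and~$x'$ are conjugate in~$\bJ'/J'^1$.
\end{proof}

\subsection{Normalized traces.}
The discussion in this subsection applies to both~$G$ and~$G'$.
Since $\fJ^1\fJ^1\subset\fH^1$, the group $V=J^1/H^1$ is isomorphic to $\fJ^1/\fH^1$, and left multiplication by~$\cO_E$ makes it an $\be$-vector space.
Any $x\in\bJ_E$ acts linearly on~$V$ by conjugation.
For an extension~$\bk$ of~$\eta$ to~$\bJ$, put
\[
c(x)=\dim_\be V^x,\qquad\ntr\bk(x)=(-\sqrt q\,)^{-c(x)}\tr\bk(x).
\]
The computation of the absolute value in the next proof is classical, see~\cite{How73}.

\begin{lemma}\label{normalizedtrace}
Let $x\in\bJ_E$.
\begin{enumerate}
\item The trace of~$\bk$ does not vanish identically on~$xJ^1_E$.
\item If~$\bk$ has finite image, then $\ntr\bk(x)$ is zero or a root of unity.
\end{enumerate}
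\end{lemma}
\begin{proof}
After a twist we may assume that~$\bk$ has finite image.
The operators~$\eta(v)$, for~$v$ in a set of representatives of~$V$, form a basis of the endomorphisms of the space of~$\eta$.
Computing the trace of conjugation by~$\bk(x)$ in this basis gives
\[
|\tr\bk(x)|^2=\sum_{v\in V^x}\theta([x,v]).
\]
The summand is a character~$\gamma_x$ of~$V^x$.
So the sum is~$q^{c(x)}$ if $\gamma_x=1$, and zero otherwise.

For $j\in J^1$ we have $\gamma_{xj}=\gamma_x\cdot\theta([j,-])$.
The group~$\mu_E$ commutes with~$x$ and has order prime to~$p$.
So~$\gamma_x$ is $\mu_E$-invariant and extends to a $\mu_E$-invariant character of~$V$.
The pairing $\theta([-,-])$ on~$V$ is nondegenerate, hence this character is given by pairing with an element of~$V^{\mu_E}$, which is the image of~$J^1_E$.
This proves~(1).

For~(2), the image of $\langle x\rangle J^1$ under~$\bk$ has a normal Sylow $p$-subgroup, on which~$\bk$ is irreducible of $p$-power degree.
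Exactly one twist of~$\bk$ by a character of the quotient has determinant of $p$-power order.
By uniqueness, the traces of this twist lie in~$\mathbb Q(\mu_{p^\infty})$.
So a nonzero $\tr\bk(x)$ is a root of unity times an integer~$w$ of this field with $w\overline w=q^{c(x)}$.
There is only one prime above~$p$, so $w/\overline w$ is a unit all of whose conjugates have absolute value one.
Hence $w^2/q^{c(x)}=w/\overline w$ is a root of unity.
\end{proof}

\section{Canonical extended $\beta$-extensions.}

We keep the notation of Section~\ref{matchingsection}, and we let the rank vary.
Fix any coherent family of markings of the split groups.
We write~$\bk_b$ for the representation attached by Lemma~\ref{flat} to the order~$M_b(\fI)$.
Put
\[
\epsilon=(-1)^{n_1-m_1+d'-1},
\]
where $n_1=d'\delta$ and $m_1=n_1/d$ are the values of~$n$ and~$m$ in rank one.
In rank~$b$, the product of the signs in Proposition~\ref{traceidentity} and Lemma~\ref{levelzerotrace} is~$\epsilon^b$.

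\subsection{The Jacquet--Langlands correspondence.}

\begin{thm}\label{JLcommutes}
There is a unique coherent family of markings of the groups~$G_{b,D}$ such that
\[
\cF(\JL\pi')\cong\JL(\cF'\pi')
\]
for every~$b$ and every discrete series~$\pi'$ in~$\Rep_\Theta(G_{b,D})$.
For this family,
\begin{equation}\label{veryregular}
\tr\bk_b(x)=\epsilon^b\tr\bk'_b(x')
\end{equation}
whenever~$x$ is very regular and matches~$x'$.
\end{thm}
\begin{proof}
Let $\pi_1=\cF^{-1}(1)$, a cuspidal representation of~$G_{1,F}$, and let $\pi'_1=\JL^{-1}(\St_{d'}(\pi_1))$.
Then~$\pi'_1$ lies in $\Rep_\Theta(G_{1,D})$, so it is cuspidal, and $s(\pi'_1)=d'$ by~(\ref{JLsegments}).
For any coherent family, $\cF'\pi'_1$ is therefore a level zero representation of~$D'^\times$ with $s=d'$.
Its transfer is a twist of the Steinberg representation, so it equals $\chi\circ\Nrd$ for some $\chi\in X(P)$.
Hence exactly one coherent family satisfies $\cF'\pi'_1=1$.
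This condition is necessary for the conclusion, and we prove that it is sufficient.

By~(\ref{JLsegments}) and Remark~\ref{classification} we may assume that~$\pi'$ is cuspidal.
Let $s=s(\pi')=s(\cF'\pi')$, which divides~$d'$.
Then
\[
\cF(\JL\pi')=\St_s(\tau_1),\qquad\JL(\cF'\pi')=\St_s(\tau_2)
\]
for level zero cuspidal representations $\tau_1,\tau_2$ of the same group~$\GL_t(P)$.
We have to show that $\tau_1\cong\tau_2$.

For $a\geq1$ put $b=at$, and consider the representation $\St_{ad'/s}(\pi')$ of~$G_{b,D}$.
Apply Proposition~\ref{traceidentity} to it, and expand the two sides by Lemma~\ref{flat} and~(\ref{isotypic}).
Using Lemma~\ref{levelzerotrace}, we obtain
\begin{equation}\label{twotraces}
\tr\bk_b(x)\,h_{\tau_1}(x)=\epsilon^b\tr\bk'_b(x')\,h_{\tau_2}(x),\qquad\text{where }h_\tau(x)=\tr\bigl(x\mid\St_{ad'}(\tau)^{U^1(\fB)}\bigr),
\end{equation}
for all very regular~$x$ and matching~$x'$.

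We compute~$h_\tau$.
Let~$\xi$ be the Green parameter of~$\tau$, and let~$W$ be the generalized Steinberg representation of~$\GL_b(\be)$ attached to~$\xi$.
As a representation of $\GL_b(\be)^{\times d'}$, the space $\St_{ad'}(\tau)^{U^1(\fB)}$ is~$W^{\otimes d'}$.
This is irreducible, so~$\varpi$ acts on it by a nonzero multiple of the cyclic shift, and~$h_\tau(x)$ is a constant multiple of $\tr W(g(x))$.
If~$g(x)$ generates~$\be_b$ over~$\be$, the character formula of~\cite{SZ00} gives
\begin{equation}\label{Green}
h_\tau(x)=C_\tau\sum_{\gamma\in\Gal(\be_t/\be)}\xi^\gamma\bigl(\Nm_{\be_b/\be_t}g(x)\bigr)
\end{equation}
with $C_\tau\ne0$ independent of~$x$.
The determinant of~$\varpi$ in~$\GL_{bd'}(P)$ has valuation~$b$, so $C_{\chi\tau}=\chi(\varpi_P)^bC_\tau$ for unramified~$\chi$.

First take $\pi'=\pi'_1$.
Then $t=1$, the rank $b=a$ is arbitrary, and $\tau_1=\tau_2=1$.
The function~$h_1$ does not vanish at very regular elements, so~(\ref{twotraces}) gives~(\ref{veryregular}).

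Now let~$\pi'$ be general.
By Lemma~\ref{normalizedtrace}, every very regular coset~$xJ^1_E$ contains an element where~$\tr\bk_b$ is nonzero, and this element matches some~$x'$.
Hence (\ref{veryregular}) and~(\ref{twotraces}) imply that $h_{\tau_1}=h_{\tau_2}$ on all very regular elements.

For large~$a$, every $g\in\be_b^\times$ of order divisible by~$\ell_b$ equals~$g(x)$ for a very regular~$x$.
The norms of these~$g$ exhaust~$\be_t^\times$, because elements of order~$\ell_b$ have norm one.
By~(\ref{Green}) and linear independence of characters, $\tau_1$ and~$\tau_2$ have conjugate Green parameters and $C_{\tau_1}=C_{\tau_2}$.
So $\tau_2\cong\chi\tau_1$ for an unramified~$\chi$, and $\chi(\varpi_P)^{at}=1$ for all large~$a$.
It follows that $\chi^t=1$, and so $\tau_1\cong\tau_2$.
\end{proof}

We can now prove the first theorem of the introduction.

\begin{thm}\label{canonical}
Fix~$\rho$.
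Every group~$G_{b,D}$ has a unique marking such that $\rec(\pi)\cong\Ind_T^F(\rho\otimes\rec(\cF\pi))$ for all irreducible~$\pi$ in~$\Rep_\Theta(G_{b,D})$.
These markings form coherent families, and their equivalences commute with~$\JL$.
Their extended $\beta$-extensions satisfy~\emph{(\ref{isotypic})} and Lemma~\ref{kappacompatible}.
\end{thm}
\begin{proof}
Apply Theorem~\ref{JLcommutes} to the family of Theorem~\ref{splitLLC}.
This gives the formula for discrete series, and Remark~\ref{classification} extends it to all irreducible representations.
If the twist of this marking by~$\chi$ has the same property, then the parameter of the trivial representation of~$B^\times$ is invariant under twisting by~$\chi$.
Hence $\chi=1$.
\end{proof}

\subsection{The formula in rank one.}
Very regular elements need not exist in rank one when the residue field is small.
We avoid them by one more congruence argument.

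\begin{thm}\label{explicit}
For the family of Theorem~\ref{JLcommutes}, and all matching $x,x'$ in rank one,
\[
\ntr\bk'_1(x')=\epsilon\,\ntr\bk_1(x).
\]
No other extension of~$\eta'$ to~$\bJ'$ has this property.
\end{thm}
\begin{proof}
The statement is unchanged if both families are twisted by the same character.
So we may assume that~$\bk_1$ has finite image.
Since~$\JL$ preserves central characters, all the~$\bk_b$ and~$\bk'_b$ then have finite image.

Let~$b$ be a large odd integer and let $\ell=\ell_b$.
There is a prime~$\mathfrak l$ of~$\overline{\mathbb Q}$ above~$\ell$ such that
\begin{equation}\label{squareroot}
(-\sqrt q\,)^b\equiv1\pmod{\mathfrak l}.
\end{equation}
Indeed, if~$q$ is a square then~$\sqrt q$ has order~$2b$ modulo~$\ell$.
Otherwise the left side is congruent to~$\pm1$ at every prime above~$\ell$, and Galois conjugation changes its sign.

We compute~$\tr\bk_b$ at the diagonal element~$x$, taking for~$M$ the product of~$b$ copies of the group of rank one.
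By fact~(b) and Lemma~\ref{kappacompatible}, the restriction of~$\bk_b$ to $\langle x\rangle J^1$ is induced from the representation~$\bk_1^{\otimes b}$ of~$\langle x\rangle J^1_Q$.
The lattices~$\fJ^1$ and~$\fH^1$ in rank~$b$ are the matrices over those in rank one.
So the coset space $(J^1\cap\overline N)/(H^1\cap\overline N)$ is a product of $b(b-1)/2$ copies of the space~$V$ of rank one, with~$x$ acting diagonally.
If $y\in J^1\cap\overline N$ represents a fixed coset, then $y^{-1}xy\in x(H^1\cap\overline N)$, and $H^1\cap\overline N$ acts trivially.
Therefore
\[
\tr\bk_b(x)=q^{c(x)b(b-1)/2}\bigl(\tr\bk_1(x)\bigr)^b\equiv\bigl(\ntr\bk_1(x)\bigr)^b\pmod{\mathfrak l},
\]
where~$c(x)$ is computed in rank one and the congruence comes from~(\ref{squareroot}).
The same holds for~$\bk'_b$ and~$x'$.

Choose $\zeta\in\GL_b(\cO_E)$ of order~$\ell$ whose reduction lies in~$\be_b^\times$.
It commutes with the diagonally embedded algebra~$\breve A$ of rank one, so $\zeta x$ matches~$\zeta x'$.
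The element $g(\zeta x)$ is the reduction of~$\zeta^{d'}$ times a scalar, so~$\zeta x$ is very regular once $\ell>ed'$.
Since~$\zeta$ has order~$\ell$ and commutes with~$x$, we have $\tr\bk_b(\zeta x)\equiv\tr\bk_b(x)$ modulo~$\mathfrak l$, and similarly for~$x'$.
Now~(\ref{veryregular}) gives
\[
\bigl(\ntr\bk_1(x)\bigr)^b\equiv\bigl(\epsilon\,\ntr\bk'_1(x')\bigr)^b\pmod{\mathfrak l}.
\]
By Lemma~\ref{normalizedtrace}, each of the two numbers in brackets is zero or a root of unity, and they do not depend on~$b$.
So the congruence is an equality for all large odd~$b$.
Two consecutive odd integers are coprime, hence the two numbers are equal.

For uniqueness, assume that the twist of~$\bk'_1$ by $\chi\in X(P)$ has the same property.
By Lemmas~\ref{Langequation} and~\ref{normalizedtrace}, every coset of~$J'^1_E$ in~$\varpi J'_E$ contains an element of nonzero trace that matches some~$x$.
So $\chi\circ\Nrd$ is trivial on all uniformizers of~$D'$, and $\chi=1$.
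\end{proof}

\begin{rk}
To compute the transfer of a discrete series~$\pi'$ of endo-class~$\Theta$, choose any marking of~$\GL_{d'\delta}(F)$.
Theorem~\ref{explicit} gives~$\bk'_1$, and Proposition~\ref{coherent} extends both markings to all ranks.
Then $\JL(\pi')=\cF^{-1}(\JL(\cF'\pi'))$, where the transfer on the right is in level zero.
On cuspidal representations, $\cF$ and~$\cF'$ are given by~(\ref{compactinduction}) and Lemma~\ref{kappacompatible}.

For example, suppose that $P/F$ is totally ramified of degree~$n$ and $H^1=J^1$.
Then $d'=1$, the representations~$\bk_1$ and~$\bk'_1$ are characters, and the formula at $x=x'=\varpi_P$ reads $\bk'_1(\varpi_P)=(-1)^{n-m}\bk_1(\varpi_P)$.
For simple supercuspidal representations this is the sign found in~\cite{IT}.
\end{rk}

\end{document}
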